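# Every KdV–Burgers front is stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the traveling front of the Korteweg–de Vries–Burgers equation is spectrally, linearly and nonlinearly asymptotically stable for every ratio ν of dispersion to dissipation. Stability was previously known only for |ν| ≤ 3.9. The proof requires no computer assistance.

## 1. Introduction

The equation $u_t+uu_x=u_{xx}+\nu u_{xxx}$ has a traveling front joining any two states $u_->u_+$, unique up to translation [BS]. Normalize $u_\mp=\pm1$. The front is then stationary, and it is monotone exactly when $|\nu|\le 1/4$. As $|\nu|\to\infty$ it develops an arbitrarily long train of large oscillations.

**Previous results.**

- Canosa and Gazdag [CG] gave numerical evidence for stability in 1977.
- Pego [P] proved stability of monotone fronts. Khodja [K] and Naumkin–Shishmarev [NS] treated nearly monotone fronts.
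- Howard and Zumbrun [HZ] reduced nonlinear stability under small localized perturbations to a spectral condition.
- Barker, Bronski, Hur and Yang [BBHY] proved stability under large perturbations for $|\nu|\le 1/4$ and, with computer assistance, for $0.2533\le|\nu|\le3.9$.
- Chen, Eun, Kang and Shen [CEKS] treated $1/4<|\nu|<1/2$ analytically.

Thus the known range is $|\nu|\le3.9$; see also [BCH]. The criterion of [BBHY] fails numerically beyond $|\nu|\approx4.1$. That paper poses the problem of proving even spectral stability for larger $|\nu|$, particularly in the KdV limit. We solve this problem for all ν.

For $\nu\ne0$, reflection and rescaling give
$$u_t+uu_x+u_{xxx}=\varepsilon u_{xx},\qquad \varepsilon=|\nu|^{-1/2}.\tag{1}$$
The front satisfies
$$\phi''=\varepsilon\phi'+\tfrac12(1-\phi^2),\qquad \phi(\mp\infty)=\pm1 .$$
The linearized operator and its integrated form are
$$\mathcal Av=-v'''+\varepsilon v''-(\phi v)',\qquad Lz=-z'''+\varepsilon z''-\phi z'.$$
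For $\eta>0$ let $X^j=\{z:\cosh(\eta x)z\in H^j(\mathbb R)\}$.

**Theorem.** *Let $\varepsilon>0$ be arbitrary. For every sufficiently small $\eta>0$ there are $C,\gamma,\delta>0$ such that:*

*(a) The spectrum of $\mathcal A$ on $L^2$ lies in $\{\operatorname{Re}\lambda<0\}\cup\{0\}$.*

*(b) $\|e^{tL}\|_{X^0\to X^0}\le Ce^{-\gamma t}$ for $t\ge0$.*

*(c) Let $u$ solve (1) with $u(0)=\phi+v_0$ and $\|v_0\|_{L^2}\le\delta$. There is a $C^1$ shift $\xi(t)$ such that $v(t)=u(\cdot+\xi(t),t)-\phi$ satisfies*
$$\sup_{t\ge0}\|v(t)\|_{L^2}\le C\|v_0\|_{L^2},\qquad \|v(t)\|_{H^1}+|\dot\xi(t)|\to0\quad(t\to\infty).$$
*If also $v_0\in X^0$, the convergence is exponential, so $u$ converges to a fixed translate of $\phi$.*

The constants depend on ε. Unlike [BBHY, CEKS], we require the perturbation to be small in $L^2$. Stability under large perturbations remains open for $|\nu|>3.9$.

The core of the proof is the following statement. Continuation in ε then excludes unstable spectrum.

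**Proposition.** *Let $\varepsilon>0$ and $\omega\in\mathbb R$. If $Lz=i\omega z$ and $z\in X^3$ for some $\eta>0$, then $z=0$.*

**Idea of the proof.** At $\varepsilon=0$, the eigenvalue equation about any cnoidal wave has three Hermitian first integrals, related by the Lenard recursion of KdV. Higher KdV invariants are a known tool for the stability of periodic waves [ND]. Here we deform the three integrals to $\varepsilon>0$ and combine them, with slowly varying coefficients, into a flux that is monotone in $x$. Its derivative is a quadratic form whose coefficients do not involve ω, so one pointwise inequality treats all frequencies.

## 2. The profile

Write
$$y=\phi',\quad r=1-\phi,\quad Q=1+\phi,\quad P=\tfrac12rQ,\quad V=\tfrac12r^2(1-r/3).$$
The energies $H=\frac12y^2+V$ and $\tilde H=\frac12(y+\varepsilon r)^2+V$ vanish at $-\infty$ and satisfy
$$H'=\varepsilon y^2,\qquad \tilde H'=\varepsilon rP=\varepsilon(r^2-\tfrac12r^3).\tag{2}$$
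Since $H(+\infty)=2/3$, we have $-1<\phi<2$ and
$$y^2\le y_*^2:=\tfrac43-2V=\tfrac13Q^2(2-\phi).$$
In particular $|y|\le\min(Q,1.155)$.

In this section $\varepsilon<2$. By [BS], φ has a last critical point $x_0$, decreases to its right, and oscillates about 1 to its left. Define $x_0<x_1<x_2$ by $\phi(x_1)=1$ and $\phi(x_2)=1/3$. Let $H_n$ be the value of $H$ at the $n$-th minimum from the right, and put $H_0=2/3$.

**Lemma 1.**

*(a) $H(x_0)\le\frac23(1+\pi\varepsilon)^{-1}$ and $H_{n-1}\ge(1+\pi\varepsilon)^2H_n$. If $\varepsilon\ge\frac14$, then $r\le\frac4{3(1+\pi\varepsilon)}<\frac34$ on $(-\infty,x_1]$.*

*(b) On $(x_0,\infty)$, the function $g=-y/Q>0$ satisfies $g'=g^2+\varepsilon g-r/2>0$.*

*(c) If $\varepsilon\le\frac14$, then $\varepsilon\int_{-\infty}^{x_1}r_+^3\,dx\le1$.*

*Proof.* (a) Let the well $\{V\le\varrho^2/2\}$ have endpoints $1-a$ and $1+b$. Then $b\le\varrho\le a$ and $\varrho^2(a^{-2}+b^{-2})=2+(b-a)/3\le2$, so $a+b\ge2\varrho$. Hence the closed curve $H=h$ encloses area at least $2\pi h$.

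Between consecutive critical points, counting $+\infty$ as one, the orbit stays outside the level curve on which it starts. Thus $H$ increases from $h$ by $\varepsilon\int|y||d\phi|\ge\pi\varepsilon h$. This proves the first two claims. For $\varepsilon\ge\frac14$ we get $H_1<0.21<V|_{r=3/4}$. So on $(-\infty,x_1]$ we have $r<\frac34$ and $\frac38r_+^2\le H_1$.

(b) We have $g''=(2g+\varepsilon)g'+y/2$. If $g'\le0$ somewhere, then $g',g''<0$ from there on, which contradicts $g>0$.

(c) Suppose first that $(1+\pi\varepsilon)^2\ge2$. Then $H_1\le\frac13$, so $r\le1$ and $r_+^3\le2rP$. Integrate (2) up to the last zero of $r$ before $x_0$. This bounds the quantity in (c) by $2H(x_0)\le4/(3\sqrt2)<1$.

Otherwise $\varepsilon<0.132$. Let $\Omega_n$ be the component of $\{\phi<1\}$ containing the $n$-th minimum, whose value we call $\phi_n$. The function $\psi(\phi)=r^3/P=2r^2/Q$ decreases on $(-1,1)$, and
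$$\int_{\Omega_n}r^3dx=\int_{\Omega_n}\psi\,(\phi''-\varepsilon\phi')\,dx=\int_{\phi_n}^1|\psi'|(y_L+y_R)\,d\phi .$$
Here $y_L,y_R$ are the values of $|y|$ to the left and right of the minimum.

Put $y_n=\sqrt{2H_n-2V}$, so that $y_L\le y_n\le y_R$. From $dy_R/d\phi=\varepsilon+P/y_R$ we get $y_R\le y_n+\varepsilon(\phi-\phi_n)$. Also $y_n^2=\int_{\phi_n}^\phi(1-t^2)dt\ge\frac13(\phi-\phi_n)^2$. Integrating by parts again,
$$\int_{\Omega_n}r^3dx\le\Big(1+\tfrac{\sqrt3}2\varepsilon\Big)T(H_n),\qquad T(h)=2\int_{|\phi|<1,\,V<h}\frac{r^3\,d\phi}{\sqrt{2h-2V}} .$$
Set $\varrho=\sqrt{2V}$. The ratio $\psi/\varrho=2r/(Q\sqrt{1-r/3})$ increases with ϱ. Therefore
$$T(h)/h=4\int_0^{\pi/2}(\psi/\varrho)\big|_{\varrho=\sqrt{2h}\sin t}\,\sin^2t\,dt$$
increases with $h$. By (a), $H_{n-1}-H_n\ge2\pi\varepsilon H_n$. Using Fubini's theorem and then $2+\phi=4\sin^2t$,
$$\begin{aligned}\sum_n\varepsilon T(H_n)&\le\int_0^{2/3}\frac{T(h)}{2\pi h}dh=\frac2\pi\int_{-1}^1\frac{r^3}\varrho\arctan\frac{y_*}\varrho\,d\phi\\&=\frac{8\sqrt3}\pi\int_{\pi/6}^{\pi/3}(3-4\sin^2t)^2\Big(3t-\frac\pi2\Big)\cos t\,dt\\&=\frac{144}5-\frac{4464-1312\sqrt3}{25\pi}<0.897 .\end{aligned}$$
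Finally, $0.897\,(1+0.132\sqrt3/2)<1$. ∎

## 3. The Proposition for ε ≥ 1

Let $k$ be a $C^1$, piecewise smooth weight, and put $m=k''+\varepsilon k'+\phi k$. Integration by parts gives a weighted form of the identity used in [P]:
$$2\operatorname{Re}\int k\bar z\,Lz=-\int(3k'+2\varepsilon k)|z'|^2+\int|z|^2\,dm .\tag{3}$$
It suffices to find $k$, bounded with two bounded derivatives, such that $3k'+2\varepsilon k>0$ and $m$ is nonincreasing. For $\varepsilon\ge2$ take $k=1$. This choice also excludes eigenvalues with $\operatorname{Re}\lambda>0$.

Let $1\le\varepsilon<2$ and $y_1=|y(x_1)|$. By Lemma 1(b),
$$\tfrac23-\tfrac12y_1^2=\varepsilon\int_0^2gQ\,dQ\ge y_1,$$
so $y_1<0.53$. Since $r\le\frac13$ on $(-\infty,x_1]$, (2) gives $\varepsilon\int_{-\infty}^{x_1}r^2\le0.6y_1^2<0.17$.

**Left of $x_1$.** Take $k=1+h$, where $h''+\varepsilon h'+h=r(1+h)$ and $h,h'\to0$ at $-\infty$. This Volterra problem is solvable because $r$ is integrable there, and it gives $m=1$. The function $\rho=(h^2+h'^2)^{1/2}$ satisfies $(\rho^2)'\le r^2(1+\rho)^2/(2\varepsilon)$. Hence
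$$2\log(1+\rho)-\frac{2\rho}{1+\rho}<0.085 .$$
So $\rho<0.4$, and $3k'+2\varepsilon k>0$.

**Right of $x_1$.** Continue $k$ with the constant value $m=\min(1,k(x_1))>0.6$. Put $v=k'$ and $e=\phi k-m$, so that
$$v'=-\varepsilon v-e,\qquad e'=\phi v+yk .$$
Let $[x_1,x_3]$ be the maximal interval on which $e\ge0$. On it $\phi>0$ and $k>0.6$, so $x_3<\infty$. Also $e^2+\phi v^2$ is nonincreasing there. Hence $e<0.4$, so $v>-0.4$ and $3v+2\varepsilon k>0$. At $x_3$ we have $e=0$ and $e'\le0$. There are two possibilities.

- **$v(x_3)\ge0$.** Continue by $v'=-\varepsilon v$, so that $m=\phi k$. Where $\phi>0$, the ratio $\phi v/|y|$ vanishes or has logarithmic derivative $r/(2g)-2\varepsilon-gQ/\phi$, which is negative by Lemma 1(b). Since $k$ is nondecreasing, the inequality $m'=\phi v-|y|k\le0$ persists. It is obvious where $\phi\le0$.

- **$v(x_3)<0$.** Keep $m$ constant while $v<0$. As long as $k>0$ we have $e<0$, because $e'<0$ where $\phi>0$ and $e\le-m$ elsewhere. Thus $(3v+2\varepsilon k)'=-\varepsilon v-3e>0$, which in turn keeps $k>0$. Once $\phi\le0$ we have $v'\ge m$, so $v$ reaches 0. Take $k$ constant from that point on. Then $m$ jumps down to $\phi k$ and decreases.

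This completes the construction. ∎

## 4. A monotone flux for ε < 1

If $\omega=0$, then $v=z'$ solves $v''-\varepsilon v'+\phi v=0$. The solutions decaying at $+\infty$ are the multiples of $\phi'$. So $z$ is a multiple of $Q$, and decay at $-\infty$ forces $z=0$. From now on, suppose for a contradiction that $\omega\ne0$ and $z\not\equiv0$.

### 4.1 Decay rates

The characteristic roots $\mu=a+ib$ at $\mp\infty$ solve $\mu^3-\varepsilon\mu^2\pm\mu+i\omega=0$. They have $b\ne0$ and
$$a(a^2-\varepsilon a\pm1)+(\varepsilon-3a)b^2=0 .$$
At $-\infty$ this excludes $0\le a\le\varepsilon/3$. At $+\infty$ it excludes $-\mu_0\le a\le0$, where $\mu_0>0$ solves $\mu_0^2+\varepsilon\mu_0=1$ and $Q\sim ce^{-\mu_0x}$. Standard ODE asymptotics give
$$z,z',z''=O(e^{\varepsilon x/3})\ \text{ at }-\infty,\qquad z,z',z''=O(Q)\ \text{ at }+\infty.\tag{4}$$

### 4.2 Three Hermitian forms

Put $d=0.24\varepsilon^2$ and
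$$f=\phi-d,\quad \kappa=P+0.4\varepsilon y,\quad z_1=z',\quad z_2=z''-0.6\varepsilon z',\quad w=\frac{yz_2-\kappa z_1}{i\omega}.$$
Then
$$\begin{aligned}f'&=y,& y'&=\kappa+0.6\varepsilon y,& \kappa'&=-fy+0.4\varepsilon\kappa,\\ z'&=z_1,& z_1'&=z_2+0.6\varepsilon z_1,& z_2'&=-fz_1-i\omega z+0.4\varepsilon z_2,\end{aligned}$$
and $w'=-yz+\varepsilon w$. Define the real quantities
$$p=\omega\operatorname{Im}(\bar zz_1),\qquad q=\omega^{-1}\operatorname{Im}(\bar z_1z_2).$$

**Convention.** In the rest of §4 and in §5, a product $ab$ of two complex quantities means $\operatorname{Re}(\bar ab)$, and $a^2=|a|^2$. Inequalities for real quadratic forms remain valid, by applying them to real and imaginary parts.

With this convention $yq=wz_1$ and $\kappa q=wz_2$. Set
$$\begin{aligned}F&=q+\tfrac12z^2,\\ \Phi_1&=wz+3zz_2-\tfrac32z_1^2+\tfrac32fz^2,\\ \Phi_2&=\tfrac12w^2+wz_2+fwz+(\tfrac92z_2^2+9p)+3fzz_2+(\tfrac32f^2+2\kappa)z^2-3yzz_1+3fz_1^2 .\end{aligned}$$
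Assign weight 0 to $z,f$, weight 0.6 to $z_1,y,p$, weight 0.4 to $z_2,\kappa$, and weight 1 to $w$. Let $\mathcal N$ multiply each monomial by its total weight. Then
$$F'=\varepsilon(F-\tfrac12z^2),\qquad \Phi_1'=yF+\varepsilon\mathcal N\Phi_1,\qquad \Phi_2'=\varepsilon\mathcal N\Phi_2,\tag{5}$$
$$(z_1z_2)'=z_2^2-fz_1^2-p+\varepsilon z_1z_2.\tag{6}$$
These follow by differentiation. For example, apart from the $\varepsilon\mathcal N$ terms, the eight summands of $\Phi_2$ have derivatives
$$-ywz,\qquad -fwz_1-\kappa zz_1,\qquad ywz-fyz^2+fwz_1,\qquad -9fz_1z_2,$$
$$3yzz_2+3fz_1z_2-3f^2zz_1,\qquad fyz^2+(3f^2+4\kappa)zz_1,$$
$$-3\kappa zz_1-3yz_1^2-3yzz_2,\qquad 3yz_1^2+6fz_1z_2,$$
and these sum to zero.

**Lemma 2.** *On $(x_0,\infty)$,*
$$\mathcal T:=2zz_2-0.8\varepsilon zz_1+\tfrac12(3\phi-1)z^2\ge0 .$$
*On $[x_2,\infty)$ we have $z\ne0$, $zz_1\le0$, $F\le\frac12z^2$ and $wz\le0$.*

*Proof.* Let $R=(z_1+gz)^2$. Differentiation, using the equation for $g$, gives
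$$\Big(\frac{\mathcal T-R}Q\Big)'=\frac{yz^2-(3g+2\varepsilon)R}Q\le0 .$$
The quotient tends to 0 at $+\infty$ by (4), so $\mathcal T\ge0$.

Where $\phi\le\frac13$ this implies $(z^2)''-\varepsilon(z^2)'\ge0$. Hence $z^2$ is nonincreasing there, and so it is nowhere zero. By (5),
$$F=\frac\varepsilon2\int_x^\infty e^{\varepsilon(x-t)}z^2(t)\,dt\le\tfrac12z^2 .$$
Finally, $(wz)'-\varepsilon wz=y(F-\frac32z^2)\ge0$, which gives $wz\le0$. ∎

### 4.3 The coefficients

If $\varepsilon\le\frac14$, let $U=0.19\,r_+^3$ on $(-\infty,x_1]$ and $U=0$ elsewhere. If $\varepsilon>\frac14$, let $U\equiv0$. Put
$$\alpha=\tfrac12+\varepsilon\int_{-\infty}^xU,\qquad \beta=1.8\alpha-0.9,\qquad s=(\tfrac13-\phi)\mathbf 1_{x>x_2}.$$
By Lemma 1(c), $0.5\le\alpha\le0.7$. Define σ by $\sigma(-\infty)=1-d$ and
$$\sigma'=0.4\varepsilon(f+P-\sigma)=0.4\varepsilon(1-d-\tfrac12r^2-\sigma)\qquad(x<x_2),$$
and keep it constant on $[x_2,\infty)$.

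**Lemma 3.** *If $\varepsilon\le\frac14$, then $\sigma\ge0.75$. If $\frac14<\varepsilon<1$, then*
$$\sigma\ge\sigma_*(\varepsilon):=0.944-0.24\varepsilon^2-0.16(1-\tfrac23\varepsilon)^2\ge0.68 .$$

*Proof.* For $x\le x_2$ we have $\sigma\ge1-d-0.2I$, where $I(x)=\varepsilon\int_{-\infty}^xr^2$.

If $\varepsilon\le\frac14$, then (2) and Lemma 1(c) give $I(x_1)\le\frac23+\frac12$. So $\sigma>0.75$ up to $x_1$. This persists on $[x_1,x_2]$, where $1-d-\frac12r^2>0.75$.

If $\varepsilon>\frac14$, then $r\le\frac34$ up to $x_2$, so $I(x_2)\le1.6\tilde H(x_2)$. At $x_2$, Lemma 1(b) gives $g>\frac14$, and hence $\frac13<|y|\le y_*<1$. Therefore $\tilde H(x_2)\le\frac{14}{81}+\frac12(1-\frac23\varepsilon)^2$. ∎

### 4.4 The flux identity

Define
$$\mathcal E=\alpha\Phi_2-2\Phi_1+2(f-\sigma)F+\varepsilon\big(0.45\,yz^2+9Uz_1z_2-0.2\,\varepsilon sz^2\big).$$
By (5) and (6),
$$(e^{-0.6\varepsilon x}\mathcal E)'=\varepsilon e^{-0.6\varepsilon x}\mathcal D,\qquad \mathcal D=\mathcal D_0+U\Psi+9(U'+0.4\varepsilon U)z_1z_2+\mathcal R,\tag{7}$$
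where
$$\begin{aligned}\mathcal D_0={}&\alpha(0.7w^2+0.8wz_2+0.9z_2^2)+(2-\alpha f)(0.6zz_2-0.4wz)+1.8(1+\alpha f)z_1^2\\&-\beta yzz_1+\big[\sigma+0.8f-0.9\alpha f^2+(0.45-0.4\alpha)\kappa\big]z^2,\\ \Psi={}&\tfrac12w^2+wz_2+fwz+13.5z_2^2+3fzz_2+(\tfrac32f^2+2\kappa)z^2-3yzz_1-6fz_1^2,\end{aligned}$$
$$\mathcal R=\begin{cases}-0.8PF=-0.8wz_2+0.32\varepsilon wz_1-0.4Pz^2,&x<x_2,\\ 0.8(f-\sigma)F+0.2\varepsilon\big[(y+0.6\varepsilon s)z^2-2szz_1\big],&x>x_2.\end{cases}$$
The quantity $p$ has cancelled, and ω does not appear.

**Lemma 4.** *$\mathcal D\ge0$ for $x<x_2$, and $\mathcal D>0$ for $x>x_2$.*

By (4), the locally Lipschitz function $e^{-0.6\varepsilon x}\mathcal E$ tends to zero at both ends, since $2/3>0.6$. Integrating (7) contradicts Lemma 4. So Lemma 4 completes the proof of the Proposition.

## 5. Proof of Lemma 4

Since $\mathcal D$ is affine in α, it suffices to treat $\alpha=0.5$ with $\varepsilon<1$, and $\alpha=0.7$ with $\varepsilon\le\frac14$. We repeatedly use the following fact: if $W>0$ and $4WC>J^2$, then
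$$Ww^2+Jwz_2+Cz_2^2+A_1wz+A_2zz_2\ge-\Gamma z^2,\qquad \Gamma=\frac{CA_1^2+WA_2^2-JA_1A_2}{4WC-J^2}.\tag{8}$$
The cases are arranged as follows.

| | $x\le x_1$, $\phi\ge1$ | $x<x_1$, $\phi<1$ | $x_1<x<x_2$ | $x>x_2$ |
|---|---|---|---|---|
| $\varepsilon>1/4$ | Case 1 | Case 1 | Case 2 | Case 3 |
| $\varepsilon\le1/4$ | Case 1 | Case 4 | Case 1 | Case 3 |

### Case 1

Here $U=U'=0$ and $0\le f\le\phi<2$, so $P\le\frac12(1-f^2)$.

For $\alpha=0.5$, the terms containing $z_1$ total at least $-0.015w^2$. Then (8) with $(W,J,C)=(0.335,-0.4,0.45)$ gives $\Gamma\le0.22(2-\alpha f)^2$. Hence
$$\mathcal D\ge(\sigma-0.116\varepsilon-0.955+1.24f-0.43f^2)z^2.\tag{9}$$
For $\alpha=0.7$, those terms total at least $-0.01w^2-0.027z^2$. Now $(W,J,C)=(0.48,-0.24,0.63)$ gives $\Gamma\le0.19(2-\alpha f)^2$. Hence
$$\mathcal D\ge(\sigma-0.93+1.33f-0.61f^2)z^2.\tag{10}$$
Both brackets are concave in $f$.

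If $\varepsilon\le\frac14$, then $\sigma\ge0.75$ and $0.31\le f\le2$. Both brackets are positive at both endpoints.

If $\varepsilon>\frac14$, then $\sigma\ge\sigma_*$ and $f\ge f_*:=1-d-\frac4{3(1+\pi\varepsilon)}$. The bracket in (9) is positive at $f=2$. At $(\sigma_*,f_*)$ it is a concave function of ε, which exceeds 0.10 at $\varepsilon=\frac14$ and 0.07 at $\varepsilon=1$.

### Case 2

Here $\alpha=0.5$, $U=0$, $0\le f\le1$, $\phi\le f+0.24$ and $\sigma\ge0.68$. In $\mathcal D-0.35\mathcal T$, the terms containing $z_1$ total at least
$$1.8z_1^2+\varepsilon z_1(0.32w+0.28z)\ge-0.03w^2-0.024z^2 .$$
By Lemma 2,
$$\begin{aligned}\mathcal D\ge{}&0.32w^2-0.4wz_2+0.45z_2^2-(0.8-0.2f)wz+(0.5-0.3f)zz_2\\&+(0.514+0.275f-0.375f^2)z^2 .\end{aligned}$$
The right side is concave in $f$. At $f=0$, (8) gives $\Gamma=0.5<0.514$. At $f=1$ it gives $\Gamma<0.31<0.414$.

### Case 3

Here $U=0$, $0\le s\le\frac43$, $f=\frac13-s-d$ and $Q=\frac43-s$. Put $\zeta=-zz_1/z^2$. Lemma 2 gives
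$$\zeta\ge0,\qquad wz\le0,\qquad F\le\tfrac12z^2,\qquad zz_2\ge(\tfrac34s-0.4\varepsilon\zeta)z^2 .$$
We also have $z_1^2\ge\zeta^2z^2$, $\kappa\ge-0.4\varepsilon Q$, $\sigma\ge0.68$, and
$$0.7w^2+0.8wz_2+0.9z_2^2\ge\tfrac23z_2^2\ge\tfrac23szz_2-\tfrac16s^2z^2 .$$
Let $K=1.2-0.6\alpha f+\frac23\alpha s$, which is positive. These inequalities give $\mathcal D\ge(c_0-c_1\zeta+c_2\zeta^2)z^2$, where
$$c_0=0.4+1.2f-0.9\alpha f^2+\tfrac34sK-\tfrac16\alpha s^2+\tfrac12ds-0.3\varepsilon Q,$$
$$c_1=0.4\varepsilon(K-s)+\beta Q,\qquad c_2=1.8(1+\alpha f).$$
The coefficients $c_1,c_2$ are affine in $s$. The coefficient $c_0$ is quadratic in $s$ with leading coefficient $-7\alpha/60$. So it suffices to check the endpoints.

| $(\alpha,s)$ | $(0.5,0)$ | $(0.5,4/3)$ | $(0.7,0)$ | $(0.7,4/3)$ |
|---|---|---|---|---|
| $c_0\ge$ | 0.10 | 0.24 | 0.60 | 0.58 |
| $c_1\le$ | 0.47 | 0.28 | 0.59 | 0.10 |
| $c_2\ge$ | 1.8 | 0.68 | 2.2 | 0.52 |

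In each column $c_1^2<4c_0c_2$, so $\mathcal D>0$.

### Case 4

Here $\varepsilon\le\frac14$, $U=0.19r^3$ and $\sigma\ge0.75$. We first remove ε from the coefficients.

Lemma 1(a) gives $y^2\le y_*^2/(1+\pi\varepsilon)$ and $(1+\pi\varepsilon)^2V\le\frac23$. If $r>1$, the second inequality implies $d<0.0042$ and
$$\varepsilon r^3\le\frac{r(2-r)^2(1+r)}{2\pi(3-r)}<\frac14 .$$
So throughout this case $\varepsilon U\le0.0475$ and $d\le0.015$.

Replace $f$ by φ and κ by $P$ in $\mathcal D$. The coefficients of $wz$ and $zz_2$ change by less than 0.008 and 0.01. The coefficient of $z_1^2$ increases by at most $0.076\varepsilon$. The coefficient of $z^2$ increases by at most 0.013 because of $f$, and by at most 0.073 because of κ.

Put
$$B=1.8+(1.8\alpha-6U)\phi,\qquad \ell=(\beta+3U)z+5.13r^2z_2 .$$
For $\phi\ge0$ we have $U\phi\le0.021$, so $B\ge1.67+0.9\phi$. For $\phi<0$ we have $B\ge1.68$. It follows that $B-0.076\varepsilon\ge B/(1+\pi\varepsilon)+2.8\varepsilon$. The terms of $\mathcal D$ containing $z_1$ are therefore at least
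$$\Big[\frac{Bz_1^2}{1+\pi\varepsilon}-yz_1\ell\Big]+\varepsilon\big[2.8z_1^2+z_1(0.32w+3.6Uz_2)\big]\ge-\frac{y_*^2}{4B}\ell^2-0.005w^2-0.2Uz_2^2 .$$
Altogether,
$$\mathcal D\ge\mathcal G:=Ww^2+Jwz_2+Cz_2^2+A_1wz+A_2zz_2+Mz^2-\frac{y_*^2}{4B}\ell^2,$$
where
$$W=0.7\alpha-0.01+\tfrac12U,\qquad J=0.8\alpha-0.8+U,\qquad C=0.9\alpha-0.01+13.3U,$$
$$A_1=-0.8+(0.4\alpha+U)\phi,\qquad A_2=1.2+(3U-0.6\alpha)\phi,$$
$$M=M_0+U(1+\tfrac12\phi^2),\qquad M_0=0.675-0.2\alpha+0.8\phi-(0.025+0.7\alpha)\phi^2 .$$
The coefficients of $\mathcal G$ depend only on φ and α.

**Case 4a: $0\le\phi<1$.** The lower bound on $B$ gives $y_*^2/(4B)\le Q/10\le1/(10r)$. Since $\ell=\beta z+0.57r^2(rz+9z_2)$,
$$\frac{y_*^2}{4B}\ell^2\le0.171U(rz+9z_2)^2+1.026\beta r^2Q\,zz_2+0.2\beta z^2 .$$
Put $\tau_1=U\phi\in[0,0.021]$ and $\tau_2=r\phi^2\in[0,0.15]$. Then $\mathcal G$ dominates the form
$$Ww^2+Jwz_2+C^*z_2^2+A_1wz+A_2^*zz_2+M^*z^2,$$
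where
$$C^*=0.9\alpha-0.01-0.56U,\qquad A_1=-0.8+0.4\alpha\phi+\tau_1,\qquad M^*=M_0+0.82U-0.2\beta,$$
$$A_2^*=1.2-0.6\alpha\phi-3.078U+6.078\tau_1-1.026\beta(1-\phi-\tau_2).$$
This form is concave in $(\phi,U,\tau_1,\tau_2)$, regarded as independent variables.

The convex curve $U=0.19(1-\phi)^3$ lies below its chord and above its tangents at $\phi=0,\frac13,1$. Hence it lies in the quadrilateral whose vertices head the next table. At each vertex we bound Γ from (8) over the extreme values of $\tau_1,\tau_2$.

| $(\phi,U)$ | $(0,0.19)$ | $(0.15,0.1)$ | $(0.5,0)$ | $(1,0)$ |
|---|---|---|---|---|
| $\alpha=0.5$: $\Gamma\le$ | 0.60 | 0.73 | 0.81 | 0.62 |
| $\alpha=0.5$: $M^*\ge$ | 0.73 | 0.76 | 0.88 | 1.00 |
| $\alpha=0.7$: $\Gamma\le$ | 0.35 | 0.42 | 0.51 | 0.43 |
| $\alpha=0.7$: $M^*\ge$ | 0.61 | 0.65 | 0.73 | 0.74 |

At every vertex $4WC^*>J^2$ and $\Gamma<M^*$. So $\mathcal G\ge0$.

**Case 4b: $\phi=-t$ with $0<t<1$.** We have
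$$y_*=(1-t)\sqrt{(2+t)/3}\le\bar y:=(1-t)(0.82+0.2t).$$
Put $Y_1=\beta\bar y+0.57r^3\bar y$ and $Y_2=5.13r^2\bar y$. By minimizing over an auxiliary variable ζ, we see that it suffices to prove positivity of
$$Ww^2+Jwz_2+Cz_2^2+A_1wz+A_2zz_2+Mz^2+B\zeta^2-\zeta(Y_1z+Y_2z_2).\tag{11}$$
Its coefficients are polynomials in $t$ of degree at most five. Expand them in the nonnegative basis $\binom5i t^i(1-t)^{5-i}$, $0\le i\le5$. This writes (11) as a convex combination of six constant forms, whose coefficients are determined by the following exact values.

| $i$ | 0 | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|---|
| $t$ | 0 | 0.2 | 0.4 | 0.6 | 0.8 | 1 |
| $t^2$ | 0 | 0 | 0.1 | 0.3 | 0.6 | 1 |
| $U$ | 0.19 | 0.304 | 0.475 | 0.722 | 1.064 | 1.52 |
| $Ut$ | 0 | 0.038 | 0.133 | 0.342 | 0.76 | 1.52 |
| $Ut^2$ | 0 | 0 | 0.019 | 0.114 | 0.456 | 1.52 |
| $\bar y$ | 0.82 | 0.696 | 0.552 | 0.388 | 0.204 | 0 |
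| $r^2\bar y$ | 0.82 | 1.024 | 1.166 | 1.144 | 0.816 | 0 |
| $r^3\bar y$ | 0.82 | 1.188 | 1.596 | 1.88 | 1.632 | 0 |

Each of the six forms has $W,B>0$. After completing the squares in $w$ and ζ, the remaining pivots are
$$\hat C=C-\frac{J^2}{4W}-\frac{Y_2^2}{4B},\qquad \hat M=M-\frac{A_1^2}{4W}-\frac{Y_1^2}{4B}-\frac1{4\hat C}\Big(A_2-\frac{JA_1}{2W}-\frac{Y_1Y_2}{2B}\Big)^2 .$$
Substitution gives these lower bounds.

| $i$ | 0 | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|---|
| $\alpha=0.5$: $\hat C$ | 0.48 | 0.74 | 2.7 | 7.4 | 13 | 20 |
| $\alpha=0.5$: $\hat M$ | 0.25 | 0.26 | 0.16 | 0.10 | 0.11 | 0.19 |
| $\alpha=0.7$: $\hat C$ | 0.68 | 0.77 | 2.6 | 7.3 | 13 | 20 |
| $\alpha=0.7$: $\hat M$ | 0.33 | 0.23 | 0.10 | 0.04 | 0.04 | 0.10 |

All pivots are positive. This proves Lemma 4, and with it the Proposition. ∎

## 6. Spectral and linear stability

We use exponential weights, following Sattinger [S]. Let ε range over a compact interval in $(0,\infty)$ containing both the given value and 2. Take η small enough that $6\eta\le\varepsilon$ and $4\varepsilon\eta+8\eta^2<1$ on this interval. Fix the translate by $\phi(0)=\frac13$ on the final decreasing branch. Then φ depends continuously on ε in $L^\infty$, because it is the stable manifold of a saddle and issues from a hyperbolic source.

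**Large λ.** Conjugation by $\cosh\eta x$ turns $L$ into
$$L_0+3\eta\tanh(\eta x)\partial^2+a_1(x)\partial+a_0(x),\qquad L_0=-\partial^3+\varepsilon\partial^2,\tag{12}$$
with bounded $a_0,a_1$. For $\operatorname{Re}\lambda\ge0$, $\lambda\neq0$, the Fourier transform gives $\|\partial^2(\lambda-L_0)^{-1}\|\le1/\varepsilon$. It also gives $\|\partial^j(\lambda-L_0)^{-1}\|\to0$ as $|\lambda|\to\infty$ for $j=0,1$. By a Neumann series, $(\lambda-L)^{-1}$ exists and is uniformly bounded on $X^0$ for $\operatorname{Re}\lambda\ge0$ and $|\lambda|\ge\Lambda$, with Λ uniform on the interval.

**Discreteness.** Identity (3) with $k=\cosh^2\eta x$ gives
$$2\operatorname{Re}\langle Lz,z\rangle_{X^0}\le-\eta\|z\|_{X^0}^2+C\int_{|x|\le C}|z|^2 .$$
By the Lumer–Phillips theorem, $L$ is a bounded, relatively compact perturbation of the generator of a semigroup of norm at most $e^{-\eta t/2}$. So its spectrum in $\operatorname{Re}\lambda>-\eta/2$ consists of isolated eigenvalues of finite multiplicity.

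**Continuation.** By the Proposition, the boundary of the half-disc $\{\operatorname{Re}\lambda\ge0,\ |\lambda|\le\Lambda\}$ lies in the resolvent set for every ε in the interval. The corresponding Riesz projection is continuous in ε, and it vanishes at $\varepsilon=2$ by §3. Hence it vanishes throughout. The resolvent is therefore bounded on the closed right half-plane. For a semigroup on a Hilbert space this implies exponential decay, by the Gearhart–Prüss theorem [Pr]. This proves (b).

For (a), let $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$. The polynomials $\mu^3-\varepsilon\mu^2\pm\mu+\lambda$ have no imaginary roots, and each has exactly one root with negative real part. So $\mathcal A-\lambda$ is Fredholm of index zero, and any $L^2$ eigenfunction decays exponentially. Integrating its equation shows that it has mean zero. Its antiderivative is then an eigenfunction of $L$ in $X^3$ for small η, which contradicts (b). ∎

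## 7. Nonlinear stability

We have $\|\partial e^{tL_0}\|_{L^2\to L^2}\le Ct^{-1/2}$ and $\|\partial e^{tL_0}\|_{L^1\to L^2}\le Ct^{-3/4}$. By Duhamel's formula and the $L^2$ energy estimate, (1) has a unique global solution in $\phi+C([0,\infty);L^2)$, smooth for $t>0$. The same argument applies to (13) below.

The shifted perturbation solves $v_t=\mathcal Av-vv_x+\dot\xi(\phi'+v_x)$. We split it as $v=a+Z_x$, where $a$ solves a damped equation and $Z$ is exponentially localized.

**The damped part.** Take η small and $K$ large, so that $\chi=K\operatorname{sech}(4\eta x)\ge|\phi'|$. Define $a$ and ξ by
$$a_t=\mathcal Aa-aa_x+\dot\xi a_x-\chi a,\qquad \dot\xi=\tfrac12\int\chi a,\qquad a(0)=v_0,\quad\xi(0)=0.\tag{13}$$
Then
$$\frac d{dt}\|a\|_2^2+2\varepsilon\|a_x\|_2^2+\int\chi a^2\le0.\tag{14}$$

For $R\ge1$ put $c=\cosh\eta x$, $k=c/(R+c)$ and $\mu=Rc/(R+c)^2\le k$. Then $k'=\eta\mu\tanh\eta x$ and $|\mu'|\le\eta\mu$. Also $|k^{(j)}|\le C\eta^j\mu$ for $j=2,3$, with an absolute constant $C$. We have
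$$\frac d{dt}\int ka^2=-\int(3k'+2\varepsilon k)a_x^2+\int\big[k'''+\varepsilon k''+\phi k'-(\phi'+2\chi)k\big]a^2+\int(\tfrac23a-\dot\xi)k'a^2 .$$
For η small and then $K$ large, the bracket is at most $-\eta\mu/2$, uniformly in $R$. By Sobolev's inequality, the last integral is at most $C\|a\|_2\int\mu(a^2+a_x^2)$. So for small δ,
$$\frac d{dt}\int ka^2\le-\frac\eta4\int\mu a^2.\tag{15}$$
Consequently $\sup_t\int_{c\ge R}a^2\le2\int kv_0^2$, which tends to 0 as $R\to\infty$. By (14), $\|a\|_2$ is nonincreasing and $a\to0$ in $L^2_{\rm loc}$ along a sequence of times. Hence $\|a(t)\|_2\to0$ and $\dot\xi\to0$. If $v_0\in X^0$, multiply (15) by $R$, integrate in time and let $R\to\infty$. This shows that the decay is exponential.

**The localized part.** Since $\int\phi'=-2$, the function $\dot\xi\phi'+\chi a$ has mean zero. Its antiderivative $h$ therefore satisfies $|h|\le Ce^{-2\eta|x|}\|\chi^{1/2}a\|_2$. By (14),
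$$\|h\|_{L^2_tX^0}+\|\dot\xi\|_{L^2_t}\le C\|v_0\|_2 .$$
The sum $a+Z_x$ solves the equation for $v$ provided that
$$Z_t=LZ+(\dot\xi-a-\tfrac12Z_x)Z_x+h,\qquad Z(0)=0.\tag{16}$$

Let $\|Z\|_*=\|Z\|_{L^\infty_tX^1}+\|Z\|_{L^2_tX^2}$. Solutions of $Z_t=LZ+G$ satisfy
$$\|Z\|_*\le C\big(\|Z(0)\|_{X^1}+\|G\|_{L^2_tX^0}\big).\tag{17}$$
Indeed, part (b) bounds $\|Z\|_{L^2_tX^0}$, and the $H^1$ energy estimate for (12) gives the rest. Moreover,
$$\|(\dot\xi-a-\tfrac12Z_x)Z_x\|_{L^2_tX^0}\le C\big(\|\dot\xi\|_{L^2_t}+\|a\|_{L^\infty_tL^2}+\|Z\|_*\big)\|Z\|_*,$$
and the corresponding estimate holds for differences. For small δ, the contraction principle gives a global solution of (16) with $\|Z\|_*\le C\|v_0\|_2$. By uniqueness, $v=a+Z_x$. This proves the bound in (c).

Since $Z\in L^2_tX^2$, there are times $t_n\to\infty$ with $\|Z(t_n)\|_{X^1}\to0$. Applying (17) on $[t_n,\infty)$ shows that $\|Z(t)\|_{X^1}\to0$. So $\|v(t)\|_2\to0$, and parabolic smoothing over unit time intervals gives convergence in $H^1$.

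If $v_0\in X^0$, then $h$ decays exponentially in time. Regard (16) as a linear equation with the known small coefficient $\dot\xi-a-\frac12Z_x$. Estimate (17) also holds with a weight $e^{\gamma't}$ for small $\gamma'>0$. Hence $Z$, and with it $v$, decays exponentially. This proves (c). ∎
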